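\documentclass[11pt]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cond}{Cond}
\DeclareMathOperator{\Liq}{Liq}
\DeclareMathOperator{\cone}{cone}
\newcommand{\intHom}{\underline{\Hom}}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Liquid Vector Spaces via Random Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\chapter*{Liquid Vector Spaces via Random Partitions}

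\section*{Preface}

These notes give a short proof of the main theorem of Clausen and Scholze on
liquid real vector spaces, \cite[Theorem 6.5]{Analytic}, and of its arithmetic
counterpart, \cite[Theorem 6.10]{Analytic}. The real theorem is proved directly
over the real numbers, and the one estimate that drives the proof is Chebyshev's
inequality.

We assume the basic properties of condensed modules and the formal properties of
analytic rings, both from \cite{Condensed}. No result of \cite{Analytic} is
assumed.

\section{Lecture I: Introduction}

Looking back on the computer verification of the main theorem on liquid vector
spaces, Scholze speaks of ``the thick jungle that this proof is'' (quoted in
\cite[Section 2.2]{CommelinTopaz}). Our aim is to describe a path that avoids
most of it.

What does the theorem say? For a profinite set $S$, let $\M_p(S)$ be the
condensed vector space of real measures on $S$ of bounded $p$-variation, and put
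$\M_{<p}(S)=\bigcup_{p'<p}\M_{p'}(S)$. For $0<p\leq 1$, the spaces $\M_{<p}(S)$
are the free objects of an abelian category of condensed vector spaces, the
$p$-liquid ones, which has a good tensor product and a good derived category.
The full statement is Theorem~\ref{thm:main}. It rests on a vanishing theorem,
whose best known instance is
\begin{equation}\label{eq:LTE}
\Ext^i(\M_{p'}(S),V)=0\qquad\text{for $i>0$, $p'<p$ and $V$ a $p$-Banach space.}
\end{equation}
This is the statement that was posed as a challenge in \cite{LTE} and then
verified in Lean.\footnote{Its classical ancestor, in degree $1$ and for
sequence spaces, is due to Kalton, \cite{Kalton}.}

Why is it hard? To compute such groups, one resolves the source by free groups
on compact Hausdorff spaces. One then meets the cohomology of these spaces with
coefficients in $V$, over which there is little control when $V$ is not locally
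convex. For this reason \cite{Analytic} replaces $\R$ by a ring $\Z((T))_r$ of
Laurent series, whose balls are profinite. The proof there reduces to normed
targets, using Harbater's theorem that $\Z((T))_{>r}$ is a principal ideal
domain. It ends with an induction on the cohomological degree, which runs over
all polyhedral lattices and needs a spectral sequence argument for approximately
exact complexes.

We replace all of these steps by three observations. In outline, they are the
following.
\begin{enumerate}
\item One should complete a resolution before mapping it anywhere. Fix
$p'<q<p$, and replace each term $\Z[E]$ of a projective resolution by $\M_q(E)$.
If the result is exact, then it is contractible, which takes care of all targets
at once. For this homological question compact Hausdorff spaces cause no
trouble: The completion of $\Z[X]$ is $\ell^q(X)$, with no higher homology.
\item The quotient $\M_{p'}(S)/\Z[S]$ is the group of measures with values in
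the circle $\R/\Z$. The circle is bounded, so a measure of large norm $c$
consists of many comparatively small pieces.
\item A cycle, unlike a cocycle, involves only a summable family of measures,
and we may decide how to cut up $S$ after seeing the cycle. If we colour the
pieces at random with $N$ colours, most of these measures fall into $N$ parts of
norm about $c/N$. After rescaling, each part costs about $N^{-q/p'}$. So the
cycle is homologous to one whose norm is about $N^{1-q/p'}$ times as large, and
a geometric series shows that it is a boundary.
\end{enumerate}
The arithmetic theorem follows from the same argument and one more short exact
sequence. A reader who wants only the real theorem may skip everything marked
``arithmetic''.

Much is still owed to \cite{Analytic}. The idea of cutting an element into $N$
parts and playing off two different scalings, the operator $T^{-1}-[T^{-1}]$,
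and the passage to the quotient by finite sums of Dirac measures all come from
Lecture IX there. The use of Mac\,Lane's cubical complex \cite{MacLane} was
suggested by Commelin. Lemma~\ref{lem:discrete} and
Propositions~\ref{prop:atomic}, \ref{prop:freecomplete} and \ref{prop:chaus}
below are versions of \cite[Propositions 2.1, 10.7, 8.2 and 10.1]{Analytic},
respectively; note that two of these appear there only after the main theorem.
The formulation of the real theory over the base ring $\Z$ is that of
\cite{Complex}. Filling a summable cycle by successive approximation is a
familiar device in $\ell^1$-homology, cf.~\cite{MatsumotoMorita}. Our
contribution is the route (1)--(3), and in particular
Theorem~\ref{thm:filling}.\footnote{In the light setting, where $S$ is
metrizable, Qin \cite{Qin} has recently identified $\M_{<p}(S)$, $p<1$, with the
derived completion of $\R[S]$ for an analytic ring defined by operators on the
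binary tree. That computation passes through integral measure modules,
controlled resolutions and a homotopy lifting criterion. We do not use it, and
we allow all profinite sets.}

We use the following facts from \cite{Condensed} freely, with the set-theoretic
conventions made there. Compact Hausdorff spaces embed fully faithfully into
condensed sets, and surjections stay surjective. Evaluation on a profinite set
commutes with filtered colimits. Over a condensed ring $K$, the modules $K[E]$
with $E$ extremally disconnected are projective generators, and products are
exact. Every such $E$ is a retract of the Stone--\v Cech compactification
$\beta I$ of a set $I$, so exactness can be tested on the $\beta I$. A complex
is called $m$-connective if its homology vanishes in degrees $<m$, and
connective if it is $0$-connective.

\section{Lecture II: Spaces of measures}

Since we want measures with values in the circle, we allow rather general
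coefficients. A norm on an abelian group $B$ is a symmetric, subadditive
function $B\to\R_{\geq 0}$ that vanishes exactly at $0$. We write $B_{\leq c}$
for the ball of radius $c$, and give finite products the sum of the norms. For a
set $X$, let $\ell^1(X,B)$ be the group of sums $\sum_x b_x[x]$ of finite norm
$\sum_x\|b_x\|$, and let $\ell^\infty(X,B)$ be the group of bounded maps
$X\to B$.

\begin{definition} A compactly normed group is a normed abelian group $A$ with a
compact Hausdorff topology on each ball, such that the inclusions of balls, the
negation, and the additions $A_{\leq c}\times A_{\leq c'}\to A_{\leq c+c'}$ are
continuous. We regard it as the condensed abelian group $\bigcup_c A_{\leq c}$.
\end{definition}

The topology need not be the one defined by the norm. A map of such condensed
groups is a homomorphism that sends each ball continuously into a ball. The
universal property of $\beta I$ gives
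\begin{equation}\label{eq:beta}
A(\beta I)=\ell^\infty(I,A).
\end{equation}

By a partition of a profinite set $S$ we always mean a finite partition into
clopen subsets.

\begin{definition} For a compactly normed group $A$, let $\M(S,A)$ be the group
of finitely additive $A$-valued functions $\mu$ on the clopen subsets of $S$ for
which
\[
\|\mu\|=\sup_{\mathcal U}\sum_{U\in\mathcal U}\|\mu(U)\|
\]
is finite, where $\mathcal U$ runs over the partitions of $S$. It is compactly
normed, with $\M(S,A)_{\leq c}$ topologized as a closed subset of
$\prod_U A_{\leq c}$.
\end{definition}

If $S=\varprojlim_i S_i$ with $S_i$ finite, then
$\M(S,A)_{\leq c}=\varprojlim_i (A^{S_i})_{\leq c}$. The sums defining $\|\mu\|$
increase under refinement. It follows that $\M(S,A)^m=\M(S,A^m)$ isometrically,
and that for every partition $\mathcal U$,
\begin{equation}\label{eq:additive}
\|\mu\|=\sum_{U\in\mathcal U}\|\mu_U\|,\qquad\text{where }\mu_U=\mu(U\cap -).
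\end{equation}

Call a sequence $0\to A'\to A\to A''\to 0$ of compactly normed groups
\emph{strict} if it is exact on underlying groups, $A'\to A$ is isometric, and
$A_{\leq c}$ maps onto $A''_{\leq c}$ for all $c$. By \eqref{eq:beta}, a strict
sequence is exact as a sequence of condensed groups.

\begin{lemma}\label{lem:strict} The functor $\M(S,-)$ preserves strict
sequences.
\end{lemma}

\begin{proof} Only the surjectivity on balls needs an argument. For finite $S$,
lift each coordinate to an element of the same norm. The general case follows,
as a cofiltered limit of surjections of compact Hausdorff spaces is surjective.
\end{proof}

\begin{lemma}\label{lem:discrete} If all balls of $A$ are finite, then the Dirac
measures define an isomorphism $A\otimes\Z[S]\cong\M(S,A)$.
\end{lemma}

\begin{proof} We may assume $S\neq\emptyset$. Given $c$, there is an $m$,
independent of $i$, such that elements of $(A^{S_i})_{\leq c}$ have at most $m$
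nonzero coordinates. Hence
\[
(A^m)_{\leq c}\times S^m\to\M(S,A)_{\leq c}:\quad (a,s)\mapsto\sum_j a_j[s_j]
\]
is a cofiltered limit of surjections of finite sets. It factors through
$A\otimes\Z[S]$, which gives surjectivity.

A section of $A\otimes\Z[S]$ is locally of the form $\sum_{j=1}^m a_j[g_j]$,
with $a_j\in A$ and continuous maps $g_j:E\to S$ from a profinite set. Suppose
that it maps to zero. Consider the decompositions $\pi$ of $\{1,\ldots,m\}$ into
blocks on each of which the $a_j$ sum to zero, and let $E_\pi\subset E$ be the
closed set where $g_j$ depends only on the block of $j$. These finitely many
sets cover $E$, and the section vanishes on each of them.
\end{proof}

Let $\Lambda=\Z[T^{-1}]$. We treat two families of compactly normed
$\Lambda$-algebras $R_r$ in parallel.
\begin{enumerate}
\item In the \emph{real case}, a radius is a number $r=2^{-q}$ with $0<q<1$. We
let $R_r=\R$, with the norm $|a|^q$, the usual topology, and $T=\tfrac12$. Thus
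$\M(S,R_r)=\M_q(S)$, and $\ell^1(X,R_r)$ is the classical $\ell^q(X)$.
\item In the \emph{arithmetic case}, a radius is a number $0<r<1$. We let
$R_r=\Z((T))_r$ be the ring of integral Laurent series $\sum a_nT^n$ of finite
norm $\sum|a_n|r^n$, with the topology of coefficientwise convergence on balls.
On each ball, the order of the pole is bounded.
\end{enumerate}
In both cases the norm is complete and submultiplicative, and $\|Ta\|=r\|a\|$.
For $r<\rho$ we have $\M(S,R_\rho)\subset\M(S,R_r)$, and we put
\[
\M(S,R_{>r})=\bigcup_{r<\rho<1}\M(S,R_\rho).
\]
In the real case this makes sense also for $r=\tfrac12$, and it equals
$\M_{<p}(S)$ when $r=2^{-p}$.

The finite $\Z[T^{\pm1}]$-linear combinations of Dirac measures that lie in a
given ball of $\M(S,R_r)$ are dense in that ball. Indeed, given $\mu$ and a
partition, move the mass $\mu(U)$ of each part to a point of $U$, and truncate
its binary or Laurent expansion.

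\begin{proposition}\label{prop:atomic} For every radius $r$, the natural map
$\ell^1(S,R_r)\to\M(S,R_r)$ is an isometric bijection on underlying groups.
\end{proposition}

\begin{proof} The map does not increase norms and is isometric on finite sums,
so it is isometric. It remains to prove surjectivity.

In the real case, consider the compact space of sequences $(a_j,s_j)_{j\geq 1}$
in $\R\times S$ with $|a_j|^q\leq c/j$ and $\sum|a_j|^q\leq c$. It maps to
$\M_q(S)_{\leq c}$ by forming $\sum a_j[s_j]$. This map is continuous, because
$\sum_j(c/j)^{1/q}<\infty$. Its image contains every finitely supported measure
in the ball, as one sees by listing the masses in order of decreasing size. So
the image is closed and dense.

In the arithmetic case, a measure is a series $\mu=\sum\mu_nT^n$ with
$\mu_n\in\M(S,\Z)$ and $\sum\|\mu_n\|r^n=\|\mu\|$, and each $\mu_n$ has finite
support by Lemma~\ref{lem:discrete}.
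\end{proof}

\begin{definition} Let $r$ be a radius. A condensed $\Lambda$-module $V$ is
$r$-complete if $\Hom_\Lambda(\M(S,R_r),V)\to V(S)$ is bijective for all
profinite sets $S$.
\end{definition}

This condition passes to kernels. In the real case it forces $T^{-1}=2$ on $V$,
and $\Lambda$-linear then just means additive.

\begin{proposition}\label{prop:freecomplete} A direct sum of modules
$\M(S_j,R_r)$ is $\rho$-complete for all radii $\rho\geq r$. A direct sum of
modules $\M(S_j,R_{>r})$ is $\rho$-complete for all radii $\rho>r$.
\end{proposition}

\begin{proof} Let $W$ be such a sum. It is a filtered union of compact Hausdorff
spaces, and $T^{-1}$ is invertible on it. A map $\M(S,R_\rho)\to W$ that kills
$S$ therefore kills a dense subset of each ball, and so is zero.

A map $f:S\to W$ factors through a ball $\M(S',R_\sigma)_{\leq c'}$, where $S'$
is a finite disjoint union of the $S_j$ and $\sigma\leq\rho$. It suffices to
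extend it to a map $\tilde f:\M(S,R_\sigma)\to\M(S',R_\sigma)$. Using
Proposition~\ref{prop:atomic}, write $\mu=\sum a_s[s]$ and set
\[
\tilde f(\mu)(U)=\sum_s a_s\,g_U(s),\qquad\text{where } g_U(s)=f(s)(U).
\]
This is $\Lambda$-linear, and $\|\tilde f(\mu)\|\leq c'\|\mu\|$. We have to
check that for each $U$ the sum is continuous on the ball $\|\mu\|\leq c$. This
is clear if $g_U$ is locally constant, as the sum is then a finite linear
combination of values of $\mu$. In the real case, $g_U$ is a uniform limit of
locally constant functions and $\sum|a_s|$ is bounded on the ball, so the sum is
a uniform limit of continuous functions. In the arithmetic case, the poles of
the $a_s$ have bounded order. Hence any given coefficient of the sum is
unchanged if we truncate $g_U$ at a high power of $T$, and the truncation is
locally constant.
\end{proof}

\section{Lecture III: The main theorem}

We can now state both theorems at once. The real case, with $r=2^{-p}$ and
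$\rho=2^{-p'}$, is \cite[Theorem 6.5]{Analytic} for all $0<p\leq 1$. The
arithmetic case is \cite[Theorem 6.10]{Analytic}.

\begin{theorem}[Clausen--Scholze]\label{thm:main} In the real case, let $K=\R$
and $\tfrac12\leq r<1$. In the arithmetic case, let $K=\Lambda$ and $0<r<1$. The
following properties of a condensed $K$-module $V$ are equivalent.
\begin{enumerate}
\item For $r<\rho<1$, every map from a profinite set $S$ to $V$ extends uniquely
to a $K$-linear map $\M(S,R_\rho)\to V$.
\item Every map from a profinite set $S$ to $V$ extends uniquely to a $K$-linear
map $\M(S,R_{>r})\to V$.
\item $V$ is the cokernel of a map between direct sums of modules
$\M(S,R_{>r})$.
\end{enumerate}
These modules form an abelian subcategory $\Liq\subset\Cond(K)$, closed under
limits, colimits and extensions. The $\M(E,R_{>r})$ with $E$ extremally
disconnected are compact projective generators. In addition:
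\begin{enumerate}
\item[{\rm(a)}] The inclusion of $\Liq$ has a left adjoint, and $\Liq$ has a
unique symmetric monoidal structure for which this adjoint is symmetric
monoidal.
\item[{\rm(b)}] The functor $D(\Liq)\to D(\Cond(K))$ is fully faithful and has a
left adjoint, and $D(\Liq)$ has a unique symmetric monoidal structure for which
this adjoint is symmetric monoidal. The adjoint and the tensor product are the
left derived functors of those in {\rm(a)}.
\item[{\rm(c)}] A complex $C$ belongs to $D(\Liq)$ exactly when its cohomology
belongs to $\Liq$. For such $C$, all profinite $S$ and all $r<\rho<1$,
\begin{equation}\label{eq:good}
R\intHom_K(\M(S,R_\rho),C)\xrightarrow{\ \sim\ }R\intHom_K(K[S],C).
\end{equation}
\end{enumerate}
\end{theorem}

The appendix to this lecture deduces this formally from the next statement. Let
$\Lambda_0$ be the image of $\Lambda$ in $R_r$. So $\Lambda_0=\Z$ in the real
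case, and $\Lambda_0=\Lambda$ in the arithmetic case.

\begin{theorem}\label{thm:key} Let $r<\rho$ be radii, let $V$ be $r$-complete,
and let $S$ be profinite. Then
\[
R\intHom_{\Lambda_0}(\M(S,R_\rho),V)\xrightarrow{\ \sim\ }
R\intHom_{\Lambda_0}(\Lambda_0[S],V).
\]
\end{theorem}

What we really prove is a vanishing theorem for measures that are easy to cut
into small parts.

\begin{theorem}\label{thm:vanishing} Let $r<\rho$ be radii. Let $A$ be a
compactly normed group with an endomorphism $\varphi$ such that
$\|\varphi a\|\leq\rho^{-1}\|a\|$ for all $a$. Assume that
\begin{enumerate}
\item[{\rm(B)}] the norm of $A$ is bounded by some $\gamma>0$; or
\item[{\rm(V)}] $A$ is a real vector space, and $\|\lambda a\|=|\lambda|\|a\|$
for $\lambda\in\R$.
\end{enumerate}
Let $T^{-1}$ act on $\M(S,A)$ through $\varphi$. Then
$R\intHom_\Lambda(\M(S,A),V)=0$ for every profinite $S$ and every $r$-complete
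$V$.
\end{theorem}

\begin{proof}[Theorem~\ref{thm:vanishing} implies Theorem~\ref{thm:key}] The
balls of $\Lambda_0\subset R_\rho$ are finite. Lemmas~\ref{lem:strict} and
\ref{lem:discrete} thus give an exact sequence
\[
0\to\Lambda_0[S]\to\M(S,R_\rho)\to M\to 0,\qquad M=\M(S,R_\rho/\Lambda_0),
\]
where $R_\rho/\Lambda_0$ is the compactly normed group described below. We need
$R\intHom_{\Lambda_0}(M,V)=0$.

In the real case, write $\rho=2^{-p'}$. Then $R_\rho/\Lambda_0$ is $\R/\Z$ with
the norm $\operatorname{dist}(a,\Z)^{p'}$, and $\varphi=2$. It satisfies (B), so
$R\intHom_\Lambda(M,V)=0$. The resolution
\[
0\to\Lambda\otimes M\xrightarrow{T^{-1}-2}\Lambda\otimes M\to M\to 0
\]
shows that $T^{-1}-2$ is then invertible on $R\intHom_\Z(M,V)$. But it acts by
zero.

In the arithmetic case, let $G$ be one of $\Z$, $\R$ and $\R/\Z$, with the usual
absolute value or the distance to $\Z$. Let $G^+$ be the group of series
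$\sum_{n\geq 1}a_nT^n$ with $a_n\in G$ and of finite norm $\sum|a_n|\rho^n$.
Give its balls the product topology, and let
$\varphi(\sum a_nT^n)=\sum_{n\geq 1}a_{n+1}T^n$. Then $R_\rho/\Lambda=\Z^+$, and
\[
0\to\Z^+\to\R^+\to(\R/\Z)^+\to 0
\]
is strict and compatible with $\varphi$. The middle term satisfies (V), and the
right term satisfies (B). Now apply Lemma~\ref{lem:strict} once more.
\end{proof}

\section*{Appendix to Lecture III: The formal part}

We use the following general result. Its proof is homological algebra over an
arbitrary condensed ring.

\begin{proposition}[{\cite[Definition 7.4, Proposition 7.5]{Condensed}}]
\label{prop:formal} Let $K$ be a condensed commutative ring. Let
$E\mapsto\M[E]$ be a functor from extremally disconnected sets to $\Cond(K)$
that takes finite disjoint unions to products, equipped with natural maps
$E\to\M[E]$. Assume that
\[
R\intHom_K(\M[E],C)\xrightarrow{\ \sim\ }R\intHom_K(K[E],C)
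\]
for all $E$ and all complexes $C=(\cdots\to C_1\to C_0\to 0)$ whose terms are
direct sums of modules $\M[E']$. Let $\mathcal C$ be the category of all $V$
with $\Hom_K(\M[E],V)=V(E)$ for all $E$.

Then $\mathcal C$ is an abelian subcategory closed under limits, colimits and
extensions, with compact projective generators $\M[E]$, and its inclusion has a
left adjoint. The functor $D(\mathcal C)\to D(\Cond(K))$ is fully faithful, and
its image consists of the complexes with cohomology in $\mathcal C$. It has a
left adjoint, the left derived functor of the previous one. Each of $\mathcal C$
and $D(\mathcal C)$ has a unique symmetric monoidal structure for which the
respective adjoint is symmetric monoidal.
\end{proposition}

\begin{proof}[Theorem~\ref{thm:key} implies Theorem~\ref{thm:main}] Call
$C\in D(\Cond(K))$ \emph{good} if \eqref{eq:good} holds for all $S$ and all
$\rho>r$. Good objects are closed under shifts, cones and derived limits. A
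complex with good cohomology is good: Use the hypercohomology spectral sequence
if it is cohomologically bounded below, and the Postnikov tower in general. For
good $C$, taking a sequence of $\rho$ decreasing to $r$ shows that
\eqref{eq:good} also holds with $R_{>r}$ in place of $R_\rho$.

We claim that a $K$-module $V$ that is $\sigma$-complete for all $\sigma>r$ is
good. Given $\rho$, apply Theorem~\ref{thm:key} to radii $\sigma<\rho$ with
$\sigma>r$. This settles the arithmetic case. In the real case it gives the
statement over $\Z$. In particular, taking $S$ to be a point, the canonical map
$V\to R\intHom_\Z(\R,V)$ is an isomorphism. By adjunction,
$R\intHom_\R(-,V)=R\intHom_\Z(-,V)$ on condensed real vector spaces, and the
claim follows.

Now let $g:W_1\to W_0$ be a map between direct sums of modules $\M(S,R_{>r})$.
By the claim and Proposition~\ref{prop:freecomplete}, the modules $W_1$, $W_0$
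and $\ker g$ are good. Hence so are the image and the cokernel of $g$. This
proves that (3) implies (1), and (1) implies (2) by passage to the limit. Suppose
that $V$ satisfies (2) just for extremally disconnected sets. Then there is a
surjection $W_0\to V$ with $W_0$ as above. Its kernel has the same property as
$V$, because $W_0$ does. Repeating the step gives (3).

So the three conditions are equivalent, and they define the category
$\mathcal C$ attached to $\M[E]=\M(E,R_{>r})$. The homology groups of a complex
as in Proposition~\ref{prop:formal} are quotients of good kernels by good
images, so such a complex is good, and the proposition applies. All objects of
$D(\Liq)$ have good cohomology, which gives \eqref{eq:good}.

It remains to identify the derived tensor product. For any profinite $S$, the
module $\M(S,R_{>r})$ lies in $\Liq$ by (3). By \eqref{eq:good} for $R_{>r}$, it
is the image of $K[S]$ under the derived left adjoint. Thus the tensor product
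of $\M[E]$ and $\M[E']$ in $D(\Liq)$ is $\M(E\times E',R_{>r})$, concentrated in
degree $0$. As the $\M[E]$ are projective generators, the tensor product on
$D(\Liq)$ is the left derived functor of the one on $\Liq$.
\end{proof}

\section{Lecture IV: Reduction to $\ell^1$-chains}

Our next task is to remove both the target $V$ and all topology from
Theorem~\ref{thm:vanishing}. Fix the radius $r$ and write $R=R_r$.

Call a condensed $\Lambda$-module free if it has the form
$P=\bigoplus_j\Lambda[E_j]$ with all $E_j$ extremally disconnected, and put
$\widehat P=\bigoplus_j\M(E_j,R)$. By Proposition~\ref{prop:freecomplete},
$P\to\widehat P$ is the universal map to an $r$-complete module. So
$P\mapsto\widehat P$ is a $\Lambda$-linear functor that preserves direct sums.
For a set $I$, define
\[
L_I:D^-(\Cond(\Lambda))\to D^-(\Lambda),\qquad
L_I(C)=\widehat P_\bullet(\beta I),
\]
where $P_\bullet\to C$ is a free resolution. This functor is exact, and it
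preserves connective objects and their direct sums.

\begin{proposition}\label{prop:split} Let $M$ be a condensed $\Lambda$-module
with $L_I(M)=0$ for all sets $I$. Then $R\Hom_\Lambda(M,V)=0$ for every
$r$-complete $V$.
\end{proposition}

\begin{proof} Let $P_\bullet\to M$ be a free resolution. By assumption
$\widehat P_\bullet$ is exact, including in degree $0$. We construct maps
$s_n:\widehat P_n\to\widehat P_{n+1}$ with $ds_n=1-s_{n-1}d$, starting from
$s_{-1}=0$. By induction, $1-s_{n-1}d$ takes values in the cycles, which are the
boundaries. Its restriction to the projective module $P_n$ therefore lifts to
$\widehat P_{n+1}$. Let $s_n$ be the unique extension of the lift to
$\widehat P_n$. The required identity holds on $P_n$, and hence on
$\widehat P_n$. Thus $\widehat P_\bullet$ is contractible, and so is
$\Hom_\Lambda(P_\bullet,V)=\Hom_\Lambda(\widehat P_\bullet,V)$.
\end{proof}

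\begin{proposition}\label{prop:chaus} For every compact Hausdorff space $X$, the
complex $L_I(\Lambda[X])$ is concentrated in degree $0$, where it is
$\ell^\infty(I,\ell^1(X,R))$, naturally in $X$.
\end{proposition}

\begin{proof} Write $F(X)=\ell^\infty(I,\ell^1(X,R))$. This is a functor of the
underlying \emph{set} of $X$, by summation along fibres. For extremally
disconnected $X$, the assertion follows from \eqref{eq:beta} and
Proposition~\ref{prop:atomic}. In general, choose a hypercover $E_\bullet\to X$
by extremally disconnected sets. Then $\Lambda[E_\bullet]$ is a free resolution
of $\Lambda[X]$, so $L_I(\Lambda[X])=F(E_\bullet)$. On underlying sets,
$E_\bullet\to X$ is a trivial Kan fibration, and hence a simplicial homotopy
equivalence. Any functor preserves these, so $F(E_\bullet)\to F(X)$ is a
resolution. Naturality follows because a map $X\to X'$ lifts to a map
$E_0\to E_0'$.
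\end{proof}

It is therefore enough to resolve by compact Hausdorff spaces, and for this we
use Mac\,Lane's complex. For an abelian group $M$, think of an element of
$M^{2^n}$ as a cube $x:\{0,1\}^n\to M$. Let $\partial_i^0x$ and $\partial_i^1x$
be its two faces in the $i$-th direction. Put $Q_n(M)=\Z[M^{2^n}]$ for
$n\geq 0$, and
\[
d=\sum_{i=1}^n(-1)^{i-1}d_i,\qquad
d_i[x]=[\partial_i^0x+\partial_i^1x]-[\partial_i^0x]-[\partial_i^1x].
\]
We have $d_id_j=d_{j-1}d_i$ for $i<j$, so $d^2=0$. For homomorphisms
$f,g:M\to M'$, let $h_{f,g}[x]=[fx,gx]$ be the cube whose faces in the first
direction are $fx$ and $gx$. Then $d_1h_{f,g}=(f+g)_*-f_*-g_*$ and
$d_{i+1}h_{f,g}=h_{f,g}d_i$, so
\begin{equation}\label{eq:homotopy}
dh_{f,g}+h_{f,g}d=(f+g)_*-f_*-g_*.
\end{equation}
By sheafification, $Q(M)$ is defined for condensed $M$. If $M$ is a
$\Lambda$-module on which $T^{-1}$ acts by $\varphi$, we let $T^{-1}$ act on
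$Q(M)$ by $\varphi_*$. The following standard fact is proved in the appendix to
this lecture.

\begin{lemma}\label{lem:Q} Let $\Phi:D^-(\Cond(\Lambda))\to D^-(\Lambda)$ be an
exact functor that preserves connective objects and their direct sums. If $M$ is
a condensed $\Lambda$-module with $\Phi(Q(M))=0$, then $\Phi(M)=0$.
\end{lemma}

Now let $M=\M(S,A)$ be as in Theorem~\ref{thm:vanishing}, and let
\[
X_n(c)=(M^{2^n})_{\leq c}.
\]
The norm of a cube is the sum of the norms of its entries, so the $\Z[X_n(c)]$
form a subcomplex of $Q(M)$. Let $B$ be a complete normed abelian group with an
automorphism $T$ such that $\|Tb\|=r\|b\|$. The groups
$C_n(c)=\ell^1(X_n(c),B)$ form a complex with bounded differentials, and we have
a bounded map of complexes
\[
\delta=T^{-1}-\varphi_*:C(\rho c)\to C(c),\qquad
b[x]\mapsto T^{-1}b[x]-b[\varphi x].
\]
As $\varphi_*$ does not increase norms,
\begin{equation}\label{eq:below}
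\|\delta y\|\geq(r^{-1}-1)\|y\|.
\end{equation}
Hence $\delta$ is injective with closed image. Its cokernel $\overline C(c)$ is
a complex of complete normed groups, for the quotient norms.

\begin{theorem}\label{thm:filling} There is an integer $N$, depending only on
$r<\rho$, with the following property. Let $n\geq 0$ and $c>0$, and in case
{\rm(B)} assume $c\geq 2^{n+5}N^2\gamma$. Then every cycle
$z\in\overline C_n(c)$ is the boundary of some $u\in\overline C_{n+1}(c)$ with
$\|u\|\leq 2N\|z\|$.
\end{theorem}

\begin{proof}[Theorem~\ref{thm:filling} implies Theorem~\ref{thm:vanishing}] We
must show that $R\Hom_\Lambda(M\otimes\Z[S'],V)=0$ for all extremally
disconnected $S'$. Fix a set $I$ and put $\Phi=L_I(-\otimes\Z[S'])$, noting that
$\Z[S']$ is flat. By Proposition~\ref{prop:split} and Lemma~\ref{lem:Q}, it
suffices to prove $\Phi(Q(M))=0$.

As for any complex of modules over a polynomial ring in one variable, $Q(M)$ is
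quasi-isomorphic to the cone of $T^{-1}\otimes 1-1\otimes\varphi_*$ on
$\Lambda\otimes Q(M)$. This cone is the colimit over $c=1,2,\ldots$ of
\[
Y(c)=\cone\bigl(T^{-1}-\varphi_*:\Lambda[X_\bullet(\rho c)]\to
\Lambda[X_\bullet(c)]\bigr).
\]
By the mapping telescope, $H_n\Phi(Q(M))=\varinjlim_cH_n\Phi(Y(c))$.

Proposition~\ref{prop:chaus}, applied to the spaces $X_n(c)\times S'$, shows
that $\Phi(Y(c))$ can be computed term by term. The result is
$\ell^\infty(I,\cone\delta)$, for the group $B=\ell^1(S',R)$. By
\eqref{eq:below} and the definition of the quotient norm, $\ell^\infty(I,-)$
preserves the exactness of
\[
0\to C(\rho c)\xrightarrow{\delta}C(c)\to\overline C(c)\to 0.
\]
Thus $\Phi(Y(c))\simeq\ell^\infty(I,\overline C(c))$. For fixed $n$ and large
$c$, Theorem~\ref{thm:filling} says that a bounded family of $n$-cycles is the
boundary of a bounded family. So $H_n\Phi(Y(c))=0$ for large $c$.
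\end{proof}

\section*{Appendix to Lecture IV: The homology of the cubical complex}

\begin{proof}[Proof of Lemma~\ref{lem:Q}] Put $\Gamma_j=H_jQ(\Z)$, so that
$\Gamma_0=\Z$. The functor $H_jQ$ on abelian groups is additive by
\eqref{eq:homotopy}, and it commutes with filtered colimits. Hence the natural
map $\Gamma_j\otimes G\to H_jQ(G)$ is an isomorphism for finite free $G$, and
then for torsion-free $G$. By sheafification, the same holds for torsion-free
condensed groups.

Let $G_\bullet$ be the \v Cech nerve of the surjection $\Z[M]\to M$. Its terms
are torsion-free, and $T^{-1}$ acts on it by functoriality. It is a resolution
of $M$. Also $Q_n(G_\bullet)$ is a resolution of $Q_n(M)$, since
$G_\bullet^{2^n}$ is the \v Cech nerve of a surjection onto $M^{2^n}$. Let $Z_j$
be the total complex of $\tau_{\geq j}Q(G_\bullet)$, where we truncate in the
direction of $Q$. Then $Z_j$ is $j$-connective, $Z_0\simeq Q(M)$, and there are
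exact triangles
\[
Z_{j+1}\to Z_j\to(\Gamma_j\otimes^LM)[j].
\]

Suppose that $\Phi(M)$ is $m$-connective, as it is for $m=0$. A two-term free
resolution of $\Gamma_j$ shows that $\Phi(\Gamma_j\otimes^LM)$ is $m$-connective
too. By descending induction from $j=m+1$, the triangles show that $\Phi(Z_j)$
is $(m+1)$-connective for $1\leq j\leq m+1$. Since $\Phi(Z_0)=0$, we find that
$\Phi(M)\simeq\Phi(Z_1)[1]$ is $(m+2)$-connective. Hence $\Phi(M)=0$.
\end{proof}

\section{Lecture V: End of the proof}

Only Theorem~\ref{thm:filling} is left. Since $r<\rho$, we can choose $k\geq 1$
with $3(r/\rho)^k\leq\tfrac18$. Put $N=\lceil 2\rho^{-k}\rceil$. Then
\begin{equation}\label{eq:N}
2/N\leq\rho^k\qquad\text{and}\qquad Nr^k\leq\tfrac18.
\end{equation}
Fix $n$ and $c$ as in the theorem. Call a cube $y\in X_n(c)$ \emph{small} if
$\|y\|\leq 2c/N$, and \emph{large} otherwise.

\begin{lemma}\label{lem:small} If $y$ is small and $b\in B$, then the class of
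$b[y]$ in $\overline C_n(c)$ has norm at most $r^k\|b\|$.
\end{lemma}

\begin{proof} For $x\in X_n(\rho c)$, we have $b[x]=Tb[\varphi x]$ in
$\overline C_n(c)$. As $\|y\|\leq\rho^kc$, we may apply this $k$ times, and get
$b[y]=T^kb[\varphi^ky]$.
\end{proof}

A \emph{splitting} of $M$ is a tuple of endomorphisms $f_1,\ldots,f_N$ of its
underlying group that commute with $\varphi$ and satisfy
\[
\sum_jf_jx=x,\qquad\sum_j\|f_jx\|=\|x\|
\]
for all $x\in M$. The same identities then hold for cubes. We cannot expect one
splitting to cut all cubes into small ones, but for any given weights it can do
so for most of them.

\begin{lemma}\label{lem:random} Let $(w_x)_{x\in X_n(c)}$ be a summable family
of nonnegative real numbers. There is a splitting such that
\[
\sum_xw_x\cdot\#\{j\mid f_jx\text{ is large}\}\leq\tfrac18\sum_xw_x.
\]
\end{lemma}

\begin{proof} In case (V), take $f_j=\tfrac1N$ for all $j$.

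In case (B), regard a cube $x$ as a measure with values in $A^{2^n}$, whose norm
is bounded by $\gamma_n=2^n\gamma$. There is a partition $\mathcal U$ of $S$
with
\begin{equation}\label{eq:fine}
\|x_U\|\leq 2\gamma_n\qquad\text{for all }U\in\mathcal U.
\end{equation}
Indeed, choose $\mathcal U$ with $\sum_U\|x(U)\|\geq\|x\|-\gamma_n$. By
\eqref{eq:additive}, the nonnegative numbers $\|x_U\|-\|x(U)\|$ add up to at
most $\gamma_n$, while $\|x(U)\|\leq\gamma_n$.

Choose a finite set $X'\subset X_n(c)$ with
$N\sum_{x\notin X'}w_x\leq\tfrac1{16}\sum_xw_x$. Condition \eqref{eq:fine} is
preserved by refinement, so one partition $\mathcal U$ works for all $x\in X'$.
Colour its parts independently and uniformly with the colours $1,\ldots,N$. Let
$f_j$ be the restriction of measures to the union of the parts of colour $j$. By
\eqref{eq:additive}, this is a splitting.

For $x\in X'$, the random variable $\|f_jx\|$ is the sum of the numbers
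$\|x_U\|$, each taken independently with probability $1/N$. Its mean is at most
$c/N$, and its variance is at most
\[
\frac1N\sum_U\|x_U\|^2\leq\frac{2\gamma_nc}N.
\]
By Chebyshev's inequality, $f_jx$ is large with probability at most
$2\gamma_nN/c$. The expected number of $j$ for which $f_jx$ is large is thus at
most $2\gamma_nN^2/c\leq\tfrac1{16}$. So for some colouring, the cubes in $X'$
contribute at most $\tfrac1{16}\sum_xw_x$ to the sum in the statement. The same
bound holds for the remaining cubes, by the choice of $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}] Let $z\in\overline C_n(c)$ be
a cycle. We claim that
\begin{equation}\label{eq:halve}
z=z'+dv,\qquad\text{with }\|z'\|\leq\tfrac12\|z\|\text{ and }\|v\|\leq N\|z\|.
\end{equation}
Represent $z$ by $\sum_xb_x[x]$ with $\sum_x\|b_x\|\leq 2\|z\|$, and apply
Lemma~\ref{lem:random} to the weights $w_x=\|b_x\|$. Put
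\[
h=\sum_{j=2}^Nh_{f_1+\cdots+f_{j-1},\,f_j}.
\]
Every cube that occurs in $f_{j*}[x]$ or in $h[x]$ has norm at most $\|x\|$. So
these operators act on $C(c)$ and on $C(\rho c)$. They commute with $\delta$,
and hence act on $\overline C(c)$, where $h$ has norm at most $N$. By
\eqref{eq:homotopy},
\[
dh+hd=1-\sum_jf_{j*}.
\]
Thus $z=z'+dv$ with $v=hz$ and $z'=\sum_jf_{j*}z$. The element $z'$ is
represented by $\sum_{x,j}b_x[f_jx]$. We bound the small terms by
Lemma~\ref{lem:small} and \eqref{eq:N}, and the large terms by
Lemma~\ref{lem:random}:
\[
\|z'\|\leq\sum_x\|b_x\|\bigl(Nr^k+\#\{j\mid f_jx\text{ is large}\}\bigr)
\leq\tfrac14\sum_x\|b_x\|\leq\tfrac12\|z\|.
\]
This proves \eqref{eq:halve}.

As $z'$ is again a cycle, we can iterate. Starting from $z_0=z$, we obtain
$z_i=z_{i+1}+dv_i$ with $\|z_i\|\leq 2^{-i}\|z\|$ and
$\|v_i\|\leq 2^{-i}N\|z\|$. The series $u=\sum_iv_i$ converges in the complete
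group $\overline C_{n+1}(c)$, with $\|u\|\leq 2N\|z\|$. Since $d$ is bounded,
$du=z$.
\end{proof}

With this, Theorems~\ref{thm:vanishing}, \ref{thm:key} and \ref{thm:main} are
proved.

\begin{remark} Each degree was treated on its own, and the constant $2N$ does
not depend on the degree; only the threshold for $c$ does. By comparison, the
induction in \cite{Analytic}, which concerns different complexes, produces
constants that grow doubly exponentially, cf.~\cite[Remark 9.9]{Analytic}.
\end{remark}

\section*{Appendix to Lecture V: Normed targets}

Normed targets played no role above. For completeness, we deduce \eqref{eq:LTE}
and its arithmetic form, \cite[Theorem 9.1]{Analytic}. Here a complete normed
group is viewed as a condensed group through its norm topology. A $p$-Banach
space is a real vector space with a complete norm such that
$\|av\|=|a|^p\|v\|$.

\begin{corollary} Let $S$ be a profinite set.
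\begin{enumerate}
\item If $0<p'<p\leq 1$ and $V$ is a $p$-Banach space, then
$R\Hom_\Z(\M_{p'}(S),V)=V(S)$.
\item If $0<r<\rho<1$ and $V$ is a complete normed $\Z[T^{\pm1}]$-module with
$\|Tv\|=r\|v\|$, then $R\Hom_\Lambda(\M(S,\Z((T))_\rho),V)=V(S)$.
\end{enumerate}
\end{corollary}

\begin{proof} We first check that $V$ is $\sigma$-complete, where
$\sigma=2^{-q}$ with $p'<q<p$ in (1), and $r<\sigma<\rho$ in (2). Extensions are
unique by density, as in Proposition~\ref{prop:freecomplete}. Let $f:S\to V$ be
continuous. In (1), extend it by $\sum a_s[s]\mapsto\sum a_sf(s)$. On each ball
$\sum|a_s|^p$ is bounded, so this map is a uniform limit of the continuous maps
attached to locally constant approximations of $f$. In (2), first extend $f$ to
$\Z[S]=\M(S,\Z)$, and then send $\sum\mu_nT^n$ to $\sum T^nf(\mu_n)$. On the
ball of radius $c$, the $n$-th term is continuous, vanishes for $n\ll 0$, and is
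bounded by $c(r/\sigma)^n\sup\|f\|$. So the series converges uniformly.

By Theorem~\ref{thm:key}, both complexes are now $R\Gamma(S,V)$. That this sits
in degree $0$ is the usual approximation argument,
cf.~\cite[Theorem 3.3]{Condensed}, which we repeat. By Cartan's criterion, it
suffices to show that for each surjection $S'\to S$ of profinite sets, every
continuous \v Cech cocycle $g$ of degree $n\geq 1$ is a coboundary. Choose a
locally constant cochain $g'$ with $\|g-g'\|\leq\epsilon$ in the supremum norm,
so that $\|dg'\|\leq(n+2)\epsilon$. Write $S'\to S$ as a cofiltered limit of
surjections of finite sets. Then $g'$ comes from a finite stage, and by
compactness we may assume that $g'$ and $dg'$ have the same norms there as in
the limit. A section at that stage gives a contracting homotopy $s$ of norm at
most $1$. Hence $\|sg'\|\leq\|g\|+\epsilon$ and $\|g-dsg'\|\leq(n+3)\epsilon$.
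Repeating this with the cocycle $g-dsg'$, for a summable sequence of
$\epsilon$'s, gives a convergent series whose coboundary is $g$.
\end{proof}

\end{document}
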